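\documentclass[leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\let\L\relax
\newcommand{\L}{\mathrm{L}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\JW}{\mathrm{JW}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\ovl}{\overline}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
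\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries The structure of contractive projections on noncommutative $\L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all contractive projections on the noncommutative $\L^p$-space of an arbitrary von Neumann algebra, for $1<p<\infty$ with $p\neq2$. This solves a problem of Arazy and Friedman. The Mazur maps exchange the contractively complemented subspaces of $\L^p$ and those of $\L^1$, and every contractive projection is induced by a normal contractive projection onto a $\JW^*$-subtriple of the algebra. This triple is a complete isometric invariant of the range, which leads to an explicit list of the possible ranges. We deduce that every $2$-contractive projection is contractively decomposable, and that every bicontractive projection is the average of the identity and an isometry.
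\end{abstract}

\tableofcontents

\section{Introduction}

A subspace of a Banach space is contractively complemented if it is the range of a linear projection of norm at most one. In the $\L^p$-space of a measure space, $p\neq2$, these subspaces are the ranges of weighted conditional expectations \cite{Dou65}, \cite{And66}, \cite{BeL74}.

Two noncommutative cases are also completely understood. Friedman and Russo \cite{FrR85} proved that a contractively complemented subspace of the predual of a von Neumann algebra is the predual of a $\JW^*$-triple, that is, of a weak* closed space of operators stable under the product
$$
\{x,y,z\}=\tfrac12(xy^*z+zy^*x).
$$
Arazy and Friedman \cite{ArF78}, \cite{ArF92} classified the contractively complemented subspaces of the Schatten spaces in terms of Cartan factors. They asked in \cite[p.~99]{ArF92} for a description valid in general noncommutative $\L^p$-spaces.

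So far, answers have required an additional assumption on the projection. Arhancet and Raynaud \cite{ArR24} treated $2$-positive projections, and positive projections are studied in \cite{Arh19}. The main theorem of \cite{Arh24} describes the contractively decomposable projections for a $\sigma$-finite algebra, by means of a two-sided change of density. Boffy \cite{Bof26} proved that their ranges are completely isometric to corners $e\L^p(\cN)(1-e)$, and a converse is obtained in \cite{Arh26a}. A $2$-contractive projection is known to be completely contractive on Schatten spaces \cite{LRR09}. By \cite{Arh26b}, the same holds for $p\in\{4,6,\frac43,\frac65\}$ and for finite rank projections on tracial spaces.

In this paper we remove all assumptions, both on the projection and on the algebra. Let $\cM$ be a von Neumann algebra. The Haagerup spaces $\L^p(\cM)$ lie in the algebra $\L^0$ of measurable operators affiliated with the continuous core of $\cM$. We call \emph{measurable triple} a linear subspace of $\L^0$ which is closed in measure and stable under $\{\cdot,\cdot,\cdot\}$. We write $x=u(x)|x|$ for the polar decomposition and
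$$
\mu_{p,q}\colon\L^p(\cM)\to\L^q(\cM),\qquad x\mapsto u(x)|x|^{p/q}
$$
for the Mazur map. Given a subspace $X$ of $\L^p(\cM)$, we let
$$
X^{(q)}=\mu_{p,q}(X),\qquad Z(X)=\ovl{\operatorname{span}}^{\,\mathrm{w}^*}\{u(x):x\in X\}\subset\cM,
$$
and we denote by $s_\ell$ and $s_r$ the suprema of the left and right supports of the elements of $X$.

\begin{thm}\label{main}
Let $\cM$ be a von Neumann algebra. Suppose $1\leq p<\infty$ with $p\neq2$. For a closed subspace $X$ of $\L^p(\cM)$, the following are equivalent.
\begin{enumerate}
\item $X$ is contractively complemented.
\item $X=\cZ\cap\L^p(\cM)$ for some measurable triple $\cZ$.
\item $X^{(q)}$ is a linear subspace of $\L^q(\cM)$ for every $1\leq q<\infty$.
\item $Z(X)$ is a $\JW^*$-subtriple of $\cM$, and there is a weak* continuous contractive projection $E$ from $\cM$ onto $Z(X)$ such that $X$ is the set of those $x\in\L^p(\cM)$ for which the functional $\tr(|x|^pu(x)^*\,\cdot\,)$ is $E$-invariant.
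\end{enumerate}
In this case $E$ is unique and every $X^{(q)}$ is contractively complemented. If $p>1$, the contractive projection $P$ onto $X$ is determined by the relations
\begin{equation}\label{formula}
P(y)=P(s_\ell ys_r),\qquad P\big(|x^*|m+m|x|\big)=|x^*|E(m)+E(m)|x|,
\end{equation}
where $y\in\L^p(\cM)$, $x\in X$ and $m\in\cM$.
\end{thm}

The exponent $2$ must be excluded, since every closed subspace of a Hilbert space is contractively complemented.

The next result extends the list of Arazy and Friedman. An involutive $*$-antiautomorphism $\alpha$ of a von Neumann algebra $\cN$ induces an isometry $\alpha_p$ of $\L^p(\cN)$ (see Section \ref{Sec-class}). For a set $I$, let $\mathrm{Sp}^p_I$ be the closed span of a family $(s_i)_{i\in I}$ of anticommuting selfadjoint unitaries in the $\L^p$-space of a normal faithful tracial state.

\begin{thm}\label{class}
Suppose $1\leq p<\infty$ with $p\neq2$. Two contractively complemented subspaces $X$ and $X'$ of noncommutative $\L^p$-spaces are isometric if and only if the triples $Z(X)$ and $Z(X')$ are isomorphic. Up to isometry, the spaces which occur are exactly the spaces
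$$
e\L^p(\cN_1)\oplus_p\{x\in\L^p(\cN_2):\alpha_px=x\}\oplus_p\{x\in\L^p(\cN_3):\beta_px=-x\}\oplus_p\Big(\bigoplus_j\L^p(\Omega_j,\mathrm{Sp}^p_{I_j})\Big)_p,
$$
where the $\cN_i$ are von Neumann algebras, $e\in\cN_1$ is a projection, $\alpha$ and $\beta$ are involutive $*$-antiautomorphisms, and the $\Omega_j$ are finite measure spaces. Any summand may be zero.
\end{thm}

A map $P$ on $\L^p(\cM)$ is $n$-contractive if $\Id\otimes P$ is contractive on $\L^p(\M_n(\cM))$. Put $P^\circ(y)=P(y^*)^*$. For $1<p<\infty$, the map $P$ is contractively decomposable if there are contractions $v_1,v_2$ such that the entrywise map $\left[\begin{smallmatrix}v_1&P\\P^\circ&v_2\end{smallmatrix}\right]$ is completely positive. It is contractively $1$-pseudo-decomposable if this map is only required to be positive \cite[Section 4]{Arh24}. The projections considered in \cite{Arh24} turn out to be exactly the $2$-contractive ones.

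\begin{thm}\label{tro}
Suppose $1<p<\infty$ with $p\neq2$. For a contractive projection $P$ on $\L^p(\cM)$ with range $X$, the following are equivalent.
\begin{enumerate}
\item $P$ is $2$-contractive.
\item $P$ is completely contractive.
\item $P$ is contractively $1$-pseudo-decomposable.
\item $P$ is contractively decomposable.
\item $Z(X)$ is a ternary ring of operators (TRO), that is, it is stable under $(a,b,c)\mapsto ab^*c$.
\end{enumerate}
In this case $X$ is completely isometric to a corner $e\L^p(\cN)(1-e)$.
\end{thm}

The last theorem answers \cite[Problem 9.4]{Arh24}. It was known for Schatten spaces \cite{ArF92}.

\begin{thm}\label{bic}
Suppose $1<p<\infty$. If $P$ and $\Id-P$ are contractive projections on $\L^p(\cM)$, then $2P-\Id$ is an isometry.
\end{thm}

We also show that the description of the ranges by interpolation spaces proposed in \cite[Conjecture 9.1]{Arh24} is false as stated (Proposition \ref{counter}).

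\paragraph{Approach of the paper}
Suppose $p>2$. As Arazy and Friedman did for Schatten spaces, we differentiate the duality mapping at a point of the range. The complex linear part of the derivative is the Levi form used in \cite{Arh26b}. We compare it with the conjugate linear part, and find that $P$ commutes with the involution and with the even part of the modular group. This even part is the cosine family of Jordan modular theory \cite{HaH84}, \cite{HaS95}. A spectral argument then shows that $P$ is positive on each Peirce $2$-space.

The main step is to move the resulting algebraic relations from the exponent $\frac1p$ to imaginary exponents. This produces a weak* closed subtriple of the core, and its closure in measure is the required measurable triple. Theorem \ref{class} follows by applying Theorem \ref{main} to the graph of an isometry.

\paragraph{Structure of the paper}
Section \ref{Sec-prelim} contains the background. Section \ref{Sec-triples} constructs projections from measurable triples. Section \ref{Sec-local} studies a projection at one point of its range, and Section \ref{Sec-core} builds the triple in the core. Theorem \ref{main} is proved in Section \ref{Sec-proof}, and the other three theorems in Sections \ref{Sec-class}, \ref{Sec-tro} and \ref{Sec-bic}. Section \ref{Sec-open} lists two questions.

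\section{Preliminaries on Haagerup noncommutative $\L^p$-spaces and triples}\label{Sec-prelim}

\paragraph{Haagerup spaces}
We refer to \cite{Ter81} and \cite{PiX03}. Let $\tilde\cM$ be the continuous core, with trace $\tau$ and dual action $\theta$, so that $\L^0=\L^0(\tilde\cM,\tau)$. An element $x\in\L^0$ has \emph{degree} $z$ if $\theta_t(x)=\e^{-zt}x$ for all $t$. The space $\L^p=\L^p(\cM)$ consists of the elements of degree $\frac1p$, and $\L^\infty=\cM$. The conjugate exponent of $p$ is $p^*$. Annihilators $V^\perp$ and adjoints $T^\dagger$ refer to the sesquilinear bracket $\la x,y\ra=\tr(y^*x)$.

The measure topology is metrizable, and on $\L^p$ it is weaker than the norm topology. A bounded sequence of $\tilde\cM$ which converges in measure converges weak*. If $c_n\to c$ boundedly and strongly* in $\tilde\cM$ and $x\in\L^p$ with $p<\infty$, then $c_nx\to cx$ and $xc_n\to xc$ in measure, because $x$ is a limit in measure of elements of $\L^2(\tilde\cM,\tau)$. If moreover $c_n\in\cM$, the convergence holds in $\L^p$.

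For a continuous function $f$ on $[0,\infty)$ with $f(0)=0$, put $f[x]=u(x)f(|x|)$. If the $f_n$ are odd polynomials with $|f-f_n|\leq\frac1n$ on $[0,n]$, then $f_n[x]\to f[x]$ in measure. Hence
\begin{equation}\label{calculus}
x\in\cZ\ \Longrightarrow\ f[x]\in\cZ\qquad\text{for every measurable triple }\cZ.
\end{equation}
We also have, for $y\in\L^0$ and positive $h,k\in\L^0$,
\begin{equation}\label{sylv}
hy+yk=0\ \Longrightarrow\ hy=yk=0.
\end{equation}
Indeed, $f(h)y=yf(-k)$ for polynomials $f$, and therefore for $f(t)=\max(t,0)$.

\paragraph{Mazur maps and projections}
By \cite{Ric15}, $\mu_{p,q}$ is a homeomorphism, and it is Lipschitz on bounded sets if $q\leq p$. For $1<p<\infty$, the map $F=\mu_{p,p^*}$ is the duality mapping of $\L^p$ up to normalization. The following is thus a special case of \cite{Cal75} and \cite{CoS70}.

\begin{lemma}\label{calvert}
Suppose $1<p<\infty$. A closed subspace $X$ of $\L^p$ is contractively complemented if and only if $F(X)$ is a linear subspace. The contractive projection $P$ onto $X$ is then unique, $\Ran P^\dagger=F(X)$ and $\ker P=F(X)^\perp$. In particular, every bounded functional on $X$ has the form $\la\cdot,F(y)\ra$ with $y\in X$.
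\end{lemma}

We let a pair $(f,g)\in\cM\times\cM$ act by $y\mapsto fy+yg$. For a closed subspace $X$ of $\L^p$, let $\g(X)$ be the set of pairs such that both $(f,g)$ and $(f^*,g^*)$ leave $X$ invariant. It is a Lie algebra for the bracket $[(f,g),(f',g')]=([f,f'],[g',g])$.

\begin{lemma}\label{lie}
Every element of $\g(X)$ leaves invariant $Z(X)$, and also each $X^{(q)}$ which is a linear subspace. If $p>1$ and $P$ is a contractive projection onto $X$, it commutes with $P$.
\end{lemma}

\begin{proof}
We may suppose that $f$ and $g$ are selfadjoint. The isometries $y\mapsto\e^{\ii tf}y\e^{\ii tg}$ preserve $X$ and commute with polar parts and Mazur maps. They commute with $P$ by uniqueness. Differentiate at $t=0$.
\end{proof}

\paragraph{Peirce projections}
We write $a\bx b=\{a,b,\cdot\}$, so that $2a\bx b$ is the pair $(ab^*,b^*a)$. We also write $a\circ b=\frac12(ab+ba)$ and $\pi(a)y=ay+ya$. For a partial isometry $u\in\cM$ with $l=uu^*$ and $r=u^*u$, put
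$$
P_2(u)y=lyr,\quad P_1(u)y=lyr^\perp+l^\perp yr,\quad P_0(u)y=l^\perp yr^\perp,\quad Q_uy=uy^*u.
$$
The projections $P_k(u)$ are contractive on each $\L^p$ and are polynomials in $u\bx u$. Their ranges are preserved by polar parts and Mazur maps. For a subspace $V$, we let $V_k(u)=V\cap\Ran P_k(u)$. We say that $y$ is orthogonal to $x$ if $y\in\Ran P_0(u(x))$.

\paragraph{Reduction to a positive element}
Let $x\in\L^p$ and $u=u(x)$. The matrix $U=\left[\begin{smallmatrix}u&1-uu^*\\1-u^*u&-u^*\end{smallmatrix}\right]$ is a unitary of $\M_2(\cM)$. The map $y\mapsto U^*(y\oplus0)$ preserves triple products, polar parts, Mazur maps and the measure topology. It sends each $\L^q$ isometrically onto a corner of $\L^q(\M_2(\cM))$, and it sends $x$ to $|x|\oplus0$. So, when we study a contractively complemented subspace at a given element, we may suppose that this element is positive.

\paragraph{Modular calculus}
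Fix a positive $D\in\L^1$ with $\tr D=1$. Let $e$ be its support and $\varphi=\tr(D\,\cdot)$. Powers of $D$ are taken on its support. On the spaces $e\L^qe$, $1\leq q\leq\infty$, we write
$$
\sigma_t=D^{\ii t}\cdot D^{-\ii t}=\e^{\ii t\Lambda},\qquad\rho_t=\tfrac12(\sigma_t+\sigma_{-t})=\cos(t\Lambda).
$$
On $e\L^2e$ the operator $\Lambda$ is selfadjoint. For a Schwartz function $\kappa$, the operator $\kappa(\Lambda)$ is an integral of the $\sigma_t$, and an integral of the $\rho_t$ if $\kappa$ is even. If $\kappa(0)=1$, then $\kappa(\Lambda/n)\to\Id$ pointwise (weak* if $q=\infty$).

Let $\cC$ be the $*$-algebra of elements of $e\cM e$ with compact Arveson spectrum. On $\cC$, the operator $f(\Lambda)$ is defined for every smooth $f$, and $\Lambda$ is a derivation. If $A\subset e\cM e$ is a weak* closed $\rho$-invariant subspace, then $A_c=A\cap\cC$ is weak* dense in $A$ and is stable under $f(\Lambda)$ for every \emph{even} smooth $f$.

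For $\Re z\geq0$, put
$$
[m]_z=D^{z/2}mD^{z/2},\qquad j_z(y)=D^zy+yD^z.
$$
For $m\in\cC$ we have $D^zm=\e^{z\Lambda}(m)D^z$, and consequently
\begin{equation}\label{shift}
D^w[m]_z=[\e^{w\Lambda/2}m]_{z+w},\quad[m]_zD^w=[\e^{-w\Lambda/2}m]_{z+w},\quad j_w[m]_z=[2\cosh(w\Lambda/2)m]_{z+w}.
\end{equation}
Let $s>0$ and $\frac1{q'}=\frac1q+s\leq1$. By \eqref{sylv}, the kernel of $j_s\colon\L^q\to\L^{q'}$ is $\L^q_0(e)$. Since $\la j_sx,y\ra=\la x,j_sy\ra$, its range is dense in $\L^{q'}_2(e)\oplus\L^{q'}_1(e)$. Moreover, $[\cC]_s$ is dense in $e\L^{1/s}e$.

The formula
$$
\la m,m'\ra_\varphi=\la j_1m,m'\ra=\varphi(m'^*m+mm'^*)
$$
defines an inner product on $\cM_2(e)\oplus\cM_1(e)$, with norm $\norm{\cdot}_\varphi$. For selfadjoint $a_n,a\in e\cM e$,
\begin{equation}\label{trotter}
\norm{a_n-a}_\varphi\to0\ \Longrightarrow\ \e^{\ii ta_n}\to\e^{\ii ta}\text{ strongly*}.
\end{equation}
Indeed, $a_n\to a$ pointwise on the dense subspace $D^{1/2}\cM e$ of $e\L^2e$, and \cite[Theorems VIII.25 and VIII.21]{ReS80} apply.

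Let $\chi=1_{(1,\infty)}(D)$. If $n\in\tilde\cM$ has degree $\ii t$, then
\begin{equation}\label{trace}
(1-\ii t)\,\tau(\chi n)=\tr(D^{1-\ii t}n)=\tr(nD^{1-\ii t}).
\end{equation}
To see this, let $m\in\cM_+$ and let $g\geq0$ be a bounded Borel function supported in $[1,\infty)$. Evaluating the dual weight of $\tr([m]_1\,\cdot)$ at $g(D)D^{-1}$ gives $\tau(mg(D))=\varphi(m)\int g(\lambda)\lambda^{-2}\,\mathrm{d}\lambda$. By linearity we may take $g(\lambda)=\lambda^{\ii t}1_{\lambda>1}$, and $m=D^{-\ii t}ne$ or $m=enD^{-\ii t}$.

\paragraph{Positive maps}
We use the lifting theorem of \cite{ArR24} (see \cite[Theorem 6.1]{Arh24}) and the extension theorem \cite[Theorem 5.1]{HJX10} in the following form.

\begin{thm}\label{lift}
Suppose $1\leq p<\infty$ and let $s=\frac1p$.
\begin{enumerate}
\item If $T$ is a positive map on $e\L^pe$ fixing $D^s$, there is a unique normal unital positive map $v$ on $e\cM e$ such that $T[m]_s=[v(m)]_s$.
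\item If $v$ is a unital positive map on $e\cM e$ preserving $\varphi$, then $[m]_s\mapsto[v(m)]_s$ extends to a contraction on $e\L^pe$.
\end{enumerate}
\end{thm}

\section{Contractive projections associated with measurable triples}\label{Sec-triples}

\begin{lemma}\label{closure}
Let $W$ be a weak* closed subtriple of $\tilde\cM$. Its closure in measure $\ovl W$ is a measurable triple, $\ovl W\cap\tilde\cM=W$, and $u(x)\in W$ for every $x\in\ovl W$.
\end{lemma}

\begin{proof}
The first assertion follows from the continuity of the product. Let $f(t)=2t/(1+t^2)$. By the resolvent identity, $x\mapsto f[x]=2x(1+x^*x)^{-1}$ is continuous in measure. Suppose that $x_n\in W$ converges in measure to a contraction $m$. The contractions $f[x_n]\in W$ converge weak* to $f[m]$, so $f[m]\in W$. Since $f$ is a homeomorphism of $[0,1]$, we get $m\in W$. Finally, $u(x)$ is the weak* limit of $f_n[x]$, where $f_n(t)=\min(nt,1)$.
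\end{proof}

\begin{prop}\label{suff}
Let $\cZ$ be a measurable triple. Put $X^q=\cZ\cap\L^q$ for $1\leq q<\infty$, and $X^\infty=Z=Z(X^1)$.
\begin{enumerate}
\item We have $\mu_{p,q}(X^p)=X^q$ for finite $p,q$, and
\begin{equation}\label{graded}
\{X^{q_1},X^{q_2},X^{q_3}\}\subset X^q\qquad\text{whenever }\tfrac1q=\tfrac1{q_1}+\tfrac1{q_2}+\tfrac1{q_3}\leq1.
\end{equation}
\item For $1\leq p\leq\infty$ there is a contractive projection from $\L^p$ onto $X^p$ with kernel $(X^{p^*})^\perp$. For $p=\infty$ it is weak* continuous, and we call it $E$.
\item For $p<\infty$ this projection satisfies \eqref{formula} with $X=X^p$, and is determined by these relations.
\end{enumerate}
\end{prop}

\begin{proof}
1. The spaces $X^q$ are norm closed, and the first assertion follows from \eqref{calculus}. Suppose $q<\infty$. By separate weak*-weak continuity, it suffices to prove \eqref{graded} when the entries taken in $Z$ are polar parts $u(x)$ with $x\in X^1$. Replace each of them by $f_n[x]\in\cZ$, where $f_n(t)=\min(nt,1)$. These contractions converge strongly*, and at least one other entry has a finite exponent. So the triple products converge in measure, and the limit lies in $\cZ\cap\L^q$. In particular $Z\bx Z\subset\g(X^1)$, and Lemma \ref{lie} gives the case $q=\infty$.

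2. For $1<p<\infty$, use Lemma \ref{calvert}. Let $z\in Z\cap(X^1)^\perp$. For $x\in X^1$,
$$
0=2\la\{z,u(x),x\},z\ra=\tr(z^*z|x|)+\tr(zz^*|x^*|).
$$
Thus $zu(x)^*=0$ for all $x\in X^1$, whence $zz^*=0$. The natural map from $X^1$ to the predual $\L^1/Z^\perp$ of $Z$ therefore has dense range. It is isometric, since $\la x,u(x)\ra=\norm{x}_1$. Composing the quotient map with its inverse gives the projection for $p=1$, and $E$ is the adjoint of this projection.

3. The first relation holds because $X^{p^*}=s_\ell X^{p^*}s_r$. Next, $|x^*|m+m|x|=2\{m,u(x),x\}$. If $m\in Z$, this element lies in $X^p$. If $m\in\ker E$ and $y\in X^{p^*}$, then
$$
\la\{m,u(x),x\},y\ra=\la m,\{y,x,u(x)\}\ra=0
$$
by \eqref{graded}. This proves the second relation. By \eqref{sylv} and duality, the elements $|x^*|m+m|x|$ span a dense subspace of $s_\ell\L^p+\L^ps_r$. So the two relations determine the projection.
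\end{proof}

\section{Local structure of a contractive projection}\label{Sec-local}

In the next three lemmas, $2<p<\infty$, $P$ is a contractive projection on $\L^p$ with range $X$, and $h\in X$ is positive of norm one. We use the modular calculus of $D=h^p$, and we put
$$
s=\tfrac1p,\qquad\nu=\tfrac12-\tfrac1p,\qquad\mathcal H=\L^2_2(e)\oplus\L^2_1(e).
$$
Thus $h=D^s$, $F(h)=D^{1-s}$, and $j_\nu$ maps $\L^p$ into $\mathcal H$ and $\mathcal H$ into $\L^{p^*}$.

\begin{lemma}\label{hess}
There is an orthogonal projection $\Pi$ on $\mathcal H$ such that $\Pi j_\nu=j_\nu P$. The projection $P$ commutes with the $P_k(e)$. On $e\L^pe$ it commutes with the involution and with the $\rho_t$.
\end{lemma}

\begin{proof}
We first differentiate $F$ at $h$. Let $a,b\in\cM$ be selfadjoint, let $c\in e\cM e$ be selfadjoint and $\sigma$-invariant, and let $y_0\in\L^p_0(e)$. The curve $\e^{\ii ta}(h+tch+ty_0)\e^{\ii tb}$ equals $h+ty+O(t^2)$, where
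$$
y=\ii(ah+hb)+ch+y_0.
$$
For small $t$, its image under $F$ is $\e^{\ii ta}\big((1+tc)^{p-1}h^{p-1}+F(ty_0)\big)\e^{\ii tb}$. Since $p>2$ and $F$ is Lipschitz on bounded sets, we obtain
\begin{equation}\label{deriv}
\lim_{t\to0}\frac{F(h+ty)-F(h)}t=\ii(ah^{p-1}+h^{p-1}b)+(p-1)ch^{p-1}.
\end{equation}
Consider the even functions
$$
\beta(\lambda)=\frac{\sinh(\lambda/2)}{4\cosh^2(\nu\lambda/2)\sinh(s\lambda)},\qquad\gamma(\lambda)=\frac{\sinh(\nu\lambda)}{\sinh(\lambda/2)}.
$$
The function $\beta$ is positive and continuous, and tends to $1$ at infinity. The function $\gamma$ is positive, and is strictly decreasing in $|\lambda|$ because $0<\nu<\frac12$. The addition formulas give
\begin{equation}\label{addition}
4\cosh^2\!\Big(\frac{\nu\lambda}2\Big)\beta(1+\gamma)=\frac{\sinh((1-s)\lambda/2)}{\sinh(s\lambda/2)},\qquad
4\cosh^2\!\Big(\frac{\nu\lambda}2\Big)\beta(1-\gamma)=\frac{\cosh((1-s)\lambda/2)}{\cosh(s\lambda/2)}.
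\end{equation}
On $\mathcal H$, define a positive invertible operator $K$ and a conjugate linear operator $C$ by
$$
K(\xi_2+\xi_1)=\beta(\Lambda)\xi_2+\xi_1,\qquad C(\xi_2+\xi_1)=\gamma(\Lambda)\xi_2^*.
$$
We claim that for every $y\in\L^p$ the limit in \eqref{deriv} exists and equals $j_\nu(K+KC)j_\nu y$.

This is immediate if $y=y_0$, or if $y=\ii(ah+hb)$ with $a,b\in\cM_1(e)$. By \eqref{shift} and \eqref{addition}, it also holds for the vectors
$$
\ii(ah+ha)=\ii[2\cosh(s\Lambda/2)a]_s,\qquad\ii(ha-ah)=\ii[2\sinh(s\Lambda/2)a]_s,\qquad ch,
$$
where $a\in\cC_{\mathrm{sa}}$. The first of these is skew-adjoint and the other two are selfadjoint. By \eqref{deriv}, the claim holds for sums of vectors of these five types.

Such sums are dense in $\L^p$. The only point to check is that $\ii\Lambda\cC_{\mathrm{sa}}$ and the selfadjoint $\sigma$-invariant elements span a weak* dense subspace of $(e\cM e)_{\mathrm{sa}}$. For $m\in\cC_{\mathrm{sa}}$, the averages $\frac1T\int_0^T\sigma_t(m)\,\mathrm dt$ differ from $m$ by elements of $\ii\Lambda\cC_{\mathrm{sa}}$, and their weak* cluster points are $\sigma$-invariant. This gives the density, and the Lipschitz property of $F$ then proves the claim.

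Let $x\in X$ and $z\in\ker P$. By Lemma \ref{calvert}, $F(h+tx)$ annihilates $z$. Hence $\la(K+KC)j_\nu x,j_\nu z\ra=0$. Replacing $x$ by $\ii x$, we see that
$$
(j_\nu x\,|\,j_\nu z)=0=(Cj_\nu x\,|\,j_\nu z),\qquad\text{where }(\xi|\eta)=\la K\xi,\eta\ra.
$$
So the closures of $j_\nu X$ and $j_\nu\ker P$, whose sum is dense, are orthogonal complements for $(\cdot|\cdot)$. Let $\Pi$ be the projection onto the first along the second. Since $(C\xi|\eta)=(C\eta|\xi)$, both closures are $C$-invariant. Thus $\Pi$ commutes with $C$, and with the Borel functions of $C^2=\gamma(\Lambda)^2\oplus0$.

By the properties of $\gamma$, these functions include $P_2(e)$ and all bounded even Borel functions of $\Lambda$ on $e\L^2e$. As $\gamma(\Lambda)$ is injective, $\Pi$ also commutes with the involution of $e\L^2e$. As $\Pi$ commutes with $K$, it is orthogonal for the original inner product.

Let $y\in X$, $k\in\{1,2\}$ and $w=PP_k(e)y$. Then $j_\nu w=j_\nu P_k(e)y$, so $w-P_k(e)y\in\L^p_0(e)$. Hence $P_k(e)w=P_k(e)y$ and $\norm w\leq\norm{P_k(e)w}$. Strict convexity gives $w=P_k(e)w$, so $P_k(e)y\in X$. Therefore $(e,e)\in\g(X)$, and $P$ commutes with the $P_k(e)$ by Lemma \ref{lie}. The last assertion follows because $j_\nu$ is injective on $e\L^pe$ and commutes with the involution and the $\rho_t$.
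\end{proof}

By reduction to a positive element, we deduce that
\begin{equation}\label{local}
P\text{ commutes with }u\bx u\text{ and with }Q_u\text{ whenever }u=u(x),\ x\in X.
\end{equation}

\begin{lemma}\label{pos}
The restriction of $P$ to $e\L^pe$ is positive. If $k\in X_2(e)$ is selfadjoint, then $k_\pm\in X$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $f$ be a projection, and let $y\in f\L^pf$ be such that $\Re y$ is positive with support $f$. Then $w=u(y)$ is a unitary of $f\cM f$, and \emph{its spectral measure is concentrated on the open right half-circle}.

Indeed, a projection $r\leq f$ with $r(\Re y)r=0$ vanishes. This shows that both supports of $y$ equal $f$, and that $\pm\ii$ are not eigenvalues of $w$. Now let $|\zeta|=1$ and $0<\varepsilon<-\Re\zeta$. Let $r$ be the spectral projection of $w$ for $\{|z-\zeta|\leq\varepsilon\}$, and put $n=r|y|r$. From $\Re(wn)=r(\Re y)r\geq0$ we get
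$$
0\leq|\Re\zeta|\,n\leq\Re\big((w-\zeta)n\big).
$$
So $|\Re\zeta|\norm n\leq\varepsilon\norm n$. Hence $n=0$ and $r=0$, which proves the observation.

We now work in $e\L^pe$. By \eqref{local} and Lemma \ref{hess}, $P$ commutes with $y\mapsto u(x)yu(x)$ for every $x\in X_2(e)$. Let $k\in X_2(e)$ be selfadjoint, and let $f,g$ be the supports of $k_+,k_-$. With $Uy=(f-g)y(f-g)$, we have $\frac12(U+U^2)y=fyf+gyg$. So $P$ commutes with this projection onto $V=f\L^pf\oplus g\L^pg$, and $X$ contains
$$
x=(k_++\ii fhf)+(-k_-+\ii ghg).
$$
Apply the observation to the multiples of these two summands by suitable powers of $\ii$. We find that $w=u(x)=w_++w_-$, where the unitaries $w_+\in f\cM f$ and $w_-\in g\cM g$ have spectral measures concentrated on the open first and second quadrants respectively.

The invertible isometry $Ty=wyw$ of $V$ commutes with $P$. On the unit circle, $|\operatorname{Im}\zeta|=\sum c_n\zeta^n$ with $\sum|c_n|<\infty$. Let $G$ be the operator equal to $\Id$ on $f\L^pf$ and to $-\Id$ on $g\L^pg$. Then
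$$
\sum_{n\in\mathbb Z}c_nT^n=\frac1{2\ii}(T-T^{-1})G.
$$
For unitaries $w_\pm$ with finite spectrum in the corresponding closed quadrants, this follows by diagonalizing $T$. The general case follows by norm approximation of $w_\pm$.

Moreover, $T-T^{-1}$ is injective. Indeed, the components of an element of its kernel satisfy $w_\pm^2y=yw_\pm^{-2}$, and the spectral measures of $w_\pm^2$ and $w_\pm^{-2}$ are concentrated on disjoint sets. It follows that $G$ commutes with $P$. So $P$ commutes with $y\mapsto fyf$ and $y\mapsto gyg$, and $k_\pm\in X$.

Finally, let $y\geq0$ and apply this to $k=Py$. Then $P(gyg)=-k_-$. Since $P^\dagger$ fixes $h^{p-1}$,
$$
0\leq\tr(h^{p-1}gyg)=-\tr(h^{p-1}k_-).
$$
Hence $k_-=0$.
\end{proof}

\begin{lemma}\label{jordan}
The space $Z=\{m\in\cM_2(e)\oplus\cM_1(e):j_sm\in X\}$ is closed in $\cM_2(e)\oplus\cM_1(e)$ for $\norm\cdot_\varphi$. The space $A=Z_2(e)$ is a $\rho$-invariant unital $\JW^*$-subalgebra of $e\cM e$. Moreover, $j_sA$ is dense in $X_2(e)$, and $(a,a)\in\g(X)$ for every $a\in A$.
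\end{lemma}

\begin{proof}
We have
\begin{equation}\label{equiv}
\norm m_\varphi\leq\norm{j_\nu j_sm}_2\leq3\norm m_\varphi,\qquad m\in\cM.
\end{equation}
Indeed, the Peirce spaces are orthogonal for both seminorms, and the two seminorms agree on $\cM_1(e)$. For $m\in\cC$, their squares are the integrals of $2\cosh(\lambda/2)$ and of $16\cosh^2(\nu\lambda/2)\cosh^2(s\lambda/2)$ against the spectral measure of $[m]_{1/2}$. The ratio of these functions lies in $[1,8]$. Regularization by $\kappa(\Lambda/n)$ gives the general case.

If $m$ is a $\norm\cdot_\varphi$-limit of elements of $Z$, then $\Pi$ fixes $j_\nu j_sm$ by \eqref{equiv}. So $Pj_sm=j_sm$ by Lemma \ref{hess}, and $Z$ is closed.

By Lemma \ref{pos} and Theorem \ref{lift}, $P[m]_s=[v(m)]_s$ for a normal unital positive projection $v$ on $e\cM e$. Pairing with $h^{p-1}$ shows that $v$ preserves $\varphi$. If $a=v(a)$ is selfadjoint, Kadison's inequality gives $v(a^2)\geq a^2$, and equality follows by applying $\varphi$. So $\Ran v$ is a $\JW^*$-subalgebra, as in \cite{Arh19}. By Lemma \ref{hess}, $v$ commutes with the $\rho_t$. By \eqref{shift} we get $Pj_s=j_sv$ on $\cC$, hence on $e\cM e$. Thus $A=\Ran v$, and $j_sA$ is dense in $X_2(e)$.

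Let $N=\{a\in A_{\mathrm{sa}}:(a,a)\in\g(X)\}$. If $k\in X_2(e)$ is selfadjoint, the supports $f_\pm$ of $k_\pm$ belong to $N$, by Lemma \ref{pos} and \eqref{local}. Moreover,
$$
\la j_sf_\pm,F(k)\ra=\pm2\tr(hk_\pm^{p-1}),
$$
and these two numbers vanish only if $k=0$. By Lemma \ref{calvert}, applied to the selfadjoint space $X_2(e)$, the space $j_sN$ is dense in the selfadjoint part of $X_2(e)$.

By \eqref{equiv}, every $a\in A_{\mathrm{sa}}$ is then a $\norm\cdot_\varphi$-limit of elements $a_n\in N$. The maps $y\mapsto\e^{\ii ta_n}y\e^{\ii ta_n}$ preserve $X$. By \eqref{trotter}, so do the maps $y\mapsto\e^{\ii ta}y\e^{\ii ta}$. Hence $a\in N$.
\end{proof}

For $p=1$, the corresponding facts are essentially due to Friedman and Russo \cite{FrR85}, and the $\rho$-invariance to Haagerup and St{\o}rmer \cite{HaS95}. We derive them from the following theorem of \cite{FrR84}: a contractive projection $E_0$ on a $\mathrm C^*$-algebra satisfies
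\begin{equation}\label{FR}
E_0\{a,b,m\}=E_0\{a,b,E_0m\},\qquad a,b\in\Ran E_0.
\end{equation}

\begin{lemma}\label{one}
Let $X$ be a contractively complemented subspace of $\L^1$. Then $Z(X)$ is a $\JW^*$-triple with predual $X$, and $Z(X)\bx Z(X)\subset\g(X)$. If $D\in X$ is positive of norm one, the conclusions of Lemma \ref{jordan} hold with $s=1$, and $j_1(Z(X)_1(e))$ is dense in $X_1(e)$.
\end{lemma}

\begin{proof}
Let $E_0$ be the adjoint of a contractive projection onto $X$, so that $\ker E_0=X^\perp$. By \eqref{FR} and duality, $\{a,b,X\}\subset X$ for $a,b\in\Ran E_0$.

Let $x\in X$ and $u=u(x)$. The contraction $E_0u$ norms $x$. By the equality case of the Cauchy--Schwarz inequality, $u'=E_0u-u$ is orthogonal to $u$. Also $u'\in X^\perp$. For $y\in X$, the element $\{E_0u,u(y),y\}=\{E_0u,E_0u(y),y\}$ lies in $X$. Pairing it with $u'$ gives
$$
\tr(u'^*u'|y|)+\tr(u'u'^*|y^*|)=0.
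$$
We deduce that $E_0a-a\in s_\ell^\perp\cM s_r^\perp$ for all $a\in Z(X)$. Hence $\{a,b,x\}=\{E_0a,E_0b,x\}\in X$ for $a,b\in Z(X)$. By Lemma \ref{lie}, $Z(X)$ is a subtriple.

The elements $E_0u(x)$ separate $X$, so they span a weak* dense subspace of $\Ran E_0$. Consequently $E=s_\ell E_0(\cdot)s_r$ is a normal contractive projection onto $Z(X)$. Its kernel is $X^\perp$, because $\la x,Em\ra=\la x,m\ra$ for $x\in X$. In particular $X$ is a predual of $Z(X)$.

Now let $D\in X$ be positive of norm one. Then $e\in Z(X)$, the projection $E$ commutes with the $P_k(e)$, and $j_1Z(X)\subset X$. So the range and the kernel of $E$ are orthogonal for $\la\cdot,\cdot\ra_\varphi$, that is, $E^\dagger j_1=j_1E$. It follows that $Z=Z(X)_2(e)\oplus Z(X)_1(e)$. This gives all the assertions except the $\rho$-invariance of $A$.

On $e\cM e$ the map $E$ is unital and contractive, hence positive, and it preserves $\varphi$. By Theorem \ref{lift}, $[m]_{1/2}\mapsto[Em]_{1/2}$ extends to an orthogonal projection $E_2$ on $e\L^2e$. With $R=(2\cosh(\Lambda/2))^{-1}$, formula \eqref{shift} gives $\la Rm,m'\ra_\varphi=\la[m]_{1/2},[m']_{1/2}\ra$. As $E$ is symmetric for both inner products, it commutes with $R$. So $E_2$ commutes with the even functions of $\Lambda$, and $E$ commutes with the $\rho_t$.
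\end{proof}

\section{Construction of a triple in the continuous core}\label{Sec-core}

\begin{prop}\label{core}
Suppose $1\leq p<\infty$ and let $s=\frac1p$. Let $X$ be a closed subspace of $\L^p$ containing $h=D^s$, with $X=X_2(e)\oplus X_1(e)$. Assume that the conclusions of Lemma \ref{jordan} hold, with $Z$ and $A$ defined as there. Assume also that $j_sB$ is dense in $X_1(e)$, where
\begin{equation}\label{defB}
B=\{b\in\cM_1(e):(be,eb)\in\g(X)\}.
\end{equation}
Then $X=\cZ\cap\L^p$ for some measurable triple $\cZ$, and $Z(X)\subset Z$.
\end{prop}

\begin{proof}
Note that $B\subset Z$, and that $X_2(e)$ is selfadjoint and $\rho$-invariant. Let $\tilde A$ and $\tilde B$ be the weak* closed spans in $\tilde\cM$ of
$$
\{[a]_{\ii t}:a\in A_c,\ t\in\R\}\qquad\text{and}\qquad\{j_{\ii t}b:b\in B,\ t\in\R\}.
$$
We show that $W=\tilde A\oplus\tilde B$ is a subtriple and that $\cZ=\ovl W$ has the required properties.

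By \eqref{shift}, for $m\in\cC$ we have
\begin{equation}\label{test}
[m]_s\in X\iff m\in A.
\end{equation}
Put $A^-=\Lambda A_c$. This is a selfadjoint space, stable under even smooth functions of $\Lambda$. Odd smooth functions of $\Lambda$ map $A_c$ into $A^-$ and $A^-$ into $A_c$. For $c>0$, the function $\sinh(c\lambda)/\lambda$ is even and has no real zero, so
\begin{equation}\label{odd}
\sinh(c\Lambda)A_c=A^-.
\end{equation}

\emph{Step 1: $\tilde A$ is a $\JW^*$-algebra.} For $a,a'\in A_c$, the space $X$ contains
$$
\pi(a)[a']_s=\Big[\,2\big(\cosh(s\Lambda/2)a\big)\circ a'-\big[\sinh(s\Lambda/2)a,a'\big]\Big]_s.
$$
Also $2\Lambda a\circ\Lambda a'=\Lambda^2(a\circ a')-\Lambda^2a\circ a'-a\circ\Lambda^2a'$. With \eqref{test} and \eqref{odd}, these identities give
\begin{equation}\label{rel}
[A^-,A_c]\subset A,\qquad A^-\circ A^-\subset A.
\end{equation}
Write $\sigma_{\pm r}(a)=c\pm d$ and $\sigma_{\pm t}(a')=c'\pm d'$, with $c,c'\in A_c$ and $d,d'\in A^-$. Then $2[a]_{2\ii t}\circ[a']_{2\ii r}=[m]_{2\ii(t+r)}$, where
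$$
m=\sigma_{-r}(a)\sigma_t(a')+\sigma_{-t}(a')\sigma_r(a)=2c\circ c'-2d\circ d'-[d',c]-[d,c'].
$$
By \eqref{rel}, $m\in A_c$. Since $\tilde A$ is selfadjoint, this completes Step 1.

\emph{Step 2: $\pi(\tilde A)\tilde B\subset\tilde B$.} If $(f,g)\in\g(X)$ with $f,g\in e\cM e$, and $b\in B$, then $[(be,eb),(f,g)]=(bf,gb)$. Hence
\begin{equation}\label{module}
gb+bf\in B.
\end{equation}
In particular $\pi(a)b\in B$ for $a\in A_c$. Thus $X$ contains
$$
j_s(\pi(a)b)=\pi\big(\cosh(s\Lambda)a\big)j_sb+\big[\sinh(s\Lambda)a,j_sb\big].
$$
By \eqref{odd} and the density of $j_sB$, we get $[d,X_1(e)]\subset X$ for all $d\in A^-$. For $a\in A_c$ we also have
$$
\big[d,[a]_s\big]=\Big[\big[\cosh(s\Lambda/2)d,a\big]-2\big(\sinh(s\Lambda/2)d\big)\circ a\Big]_s,
$$
which lies in $X$ by \eqref{rel}. So $(d,-d)\in\g(X)$, and therefore $(\sigma_t(a),\sigma_{-t}(a))\in\g(X)$ for all $t$. Now
$$
\pi([a]_{2\ii t})j_{\ii r}b=j_{\ii(2t+r)}\big(\sigma_{-t-r}(a)b+b\sigma_{t+r}(a)\big),
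$$
and this element belongs to $\tilde B$ by \eqref{module}.

\emph{Step 3: the form $\Gamma(b,b')=e(bb'^*+b'^*b)e$ maps $\tilde B\times\tilde B$ into $\tilde A$.} Let $b,b'\in B$, $f=ebb'^*e$ and $g=eb'^*be$. We have $gh+hf=2(e\bx b')j_sb\in X_2(e)$. Exchanging $b$ and $b'$ and taking adjoints, we also get $fh+hg\in X_2(e)$. So $f+g\in A$, and $hd-dh\in X$ for $d=f-g$.

Let $\kappa$ be even, smooth and compactly supported. Then $X$ contains
$$
\kappa(\Lambda)(hd-dh)=[2\sinh(s\Lambda/2)\kappa(\Lambda)d]_s,
$$
so $\sinh(s\Lambda/2)\kappa(\Lambda)d\in A_c$. Applying the even function $\sin(t\lambda)/\sinh(s\lambda/2)$ and letting $\kappa(\Lambda)$ tend to $\Id$, we obtain $\sigma_t(d)-\sigma_{-t}(d)\in A$. It follows that $\sigma_t(f)+\sigma_{-t}(g)\in A$ for all $t$. It remains to note that
$$
\Gamma(j_{2\ii t}b,j_{2\ii r}b')=[\sigma_{t+r}(f)+\sigma_{-t-r}(g)]_{2\ii(t-r)}.
$$

\emph{Step 4: $W\cap\cM\subset Z$.} Since $\tau(\chi)=1$, the map $Vy=(y\chi,\chi y)$ is weak*-weak continuous from $\tilde\cM$ into $\L^2(\tilde\cM,\tau)^2$. If $y$ has degree $\ii t$ and $m\in\cM$, then \eqref{trace} gives
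$$
(1-\ii t)\la Vy,Vm\ra=\la j_{1-\ii t}y,m\ra.
$$
In particular $\norm{Vm}=\norm m_\varphi$. If $y=j_{\ii t}b$ or $y=[a]_{\ii t}$ is one of the generators of $W$, then $j_{1-\ii t}y=j_1z$, where respectively
$$
z=b\qquad\text{or}\qquad z=\frac{\cosh((1-\ii t)\Lambda/2)}{\cosh(\Lambda/2)}\,a.
$$
In both cases $z\in Z$, and the orthogonal projection of $Vy$ onto $\ovl{V\cM}$ is $(1-\ii t)^{-1}Vz$. By continuity, this orthogonal projection maps $VW$ into $\ovl{VZ}$. So every element of $W\cap\cM$ is a $\norm\cdot_\varphi$-limit of elements of $Z$, and therefore lies in $Z$.

\emph{Step 5: if $W'\subset W$ is a weak* closed subtriple containing $\tilde A$, then $X'=\ovl{W'}\cap\L^p$ satisfies $Z(X')\subset Z$ and $X'\subset X$.} The first inclusion follows from Lemma \ref{closure} and Step 4. The space $\tilde A$ contains the von Neumann algebra spanned by the $D^{\ii t}$, so $h\in X'$. By Proposition \ref{suff}, there is a bounded projection onto $X'$ which maps $j_s\cM$ into $j_sZ(X')\subset X$. Since $P_0(e)X'=0$, the space $X'$ lies in the closure of $j_s\cM$. Hence $X'\subset X$.

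\emph{Step 6: $beb'+b'eb=0$ for $b,b'\in\tilde B$.} By polarization and separate weak* continuity, it suffices to prove that $bD^{\ii t}b=0$ for $b\in B$. Put $f=ebb^*e$, $g=eb^*be$ and $c=f+g\in A$. Applying the pair $(be,eb)$ twice to $y\in X_2(e)$ gives $2byb\in X_0(e)=\{0\}$. Hence $gyf=0$.

Fix $\varepsilon>0$ and put
$$
e'=1_{(\varepsilon,\infty)}(c),\quad a=c^{-1/2}e',\quad a'=c^{1/2}e',\quad f'=afa,\quad g'=aga=e'-f'.
$$
Since $2aya=\pi(a)^2y-\pi(a^2)y\in X_2(e)$, we have $g'yf'=0$ for all $y\in X_2(e)$.

For an integer $n\geq1$, take $y=(a'D^na')^{s/n}$. This element of $\L^p$ lies in the closure in measure of $\tilde A$, so it belongs to $X_2(e)$ by Steps 1 and 5. It is positive with support $e'$. The relation $g'yf'=0$ reads $yf'=f'yf'$. So $f'$ commutes with $y$, and then $g'f'=0$. Thus $f'$ and $g'$ are projections and $g'a'D^na'f'=0$.

Since $(ba)^*ba=g'$ and $ab(ab)^*=f'$, we obtain
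$$
be'D^ne'b=(ba)g'(a'D^na')f'(ab)=0.
$$
By approximation in measure, we may replace $D^n$ by $k(D)$ for any continuous $k$ with $k(0)=0$. By bounded pointwise convergence, we may then replace it by $D^{\ii t}$. Letting $\varepsilon\to0$ gives $bD^{\ii t}b=0$.

\emph{Step 7: conclusion.} For $a,a'\in\tilde A$ and $b,b'\in\tilde B$, block multiplication gives
\begin{gather*}
\{a,b,a'\}=0,\qquad2\{a,a',b\}=\pi(a)\pi(a'^*)b,\qquad2\{b,b',a\}=\Gamma(b,\pi(a^*)b'),\\
2\{b,a,b'\}=be\,(\pi(a^*)b')+(\pi(a^*)b')\,eb=0,\qquad bb^*b=\pi(\Gamma(b,b))b.
\end{gather*}
The second line uses Step 6, in the form $beb=0$ for the last identity. By Steps 1 to 3 and polarization, $W$ is a subtriple. Step 5 gives $\ovl W\cap\L^p\subset X$. Conversely, $j_sz=2\{z,e,h\}\in\ovl W$ for $z\in A\oplus B$, and these elements are dense in $X$. So $X=\ovl W\cap\L^p$, and $Z(X)\subset Z$ by Step 5.
\end{proof}

\section{Proof of the main theorem}\label{Sec-proof}

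One hypothesis of Proposition \ref{core} remains to be checked when $p>2$.

\begin{lemma}\label{dense}
In the setting of Lemma \ref{hess}, let $B$ be given by \eqref{defB}. Then $j_sB$ is dense in $X_1(e)$.
\end{lemma}

\begin{proof}
By Lemma \ref{jordan}, Proposition \ref{core} applies to the space $X_2(e)$, whose Peirce $1$-part is zero. It gives $Z(X_2(e))\subset A$. For $a,b\in A$, we have $2a\bx b=\pi(a\circ b^*)+\frac12[\pi(a),\pi(b^*)]\in\g(X)$. By reduction to a positive element, we obtain the following fact.
\begin{itemize}
\item[$(*)$] If $w=u(x)$ with $x\in X$, then $X_2(w)=\cZ_w\cap\L^p$ for a measurable triple $\cZ_w$, and $a\bx b\in\g(X)$ for all $a,b\in Z(X_2(w))$.
\end{itemize}

Suppose that $j_sB$ is not dense in $X_1(e)$. The latter space is contractively complemented. So there is a nonzero $y\in X_1(e)$ such that $F(y)$ annihilates $j_sB$. Let $w=u(h+y)$ and $\delta=(ww^*,w^*w)$. By \eqref{local}, $\delta\in\g(X)$.

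Decompose $\delta=\delta_{-1}+\delta_0+\delta_1$ into eigenvectors of $[(e,e),\cdot\,]$. The pairs $\delta_k$ belong to $\g(X)$, and $\delta_k$ shifts the Peirce index by $k$. Moreover, $\delta_{-1}=(b_0e,eb_0)$ for some $b_0\in B$. The Peirce $1$-component of the identity $\delta(h+y)=2(h+y)$ is $j_sb_0+\delta_0y=2y$. Pairing with $F(y)$, we get
$$
2\norm y_p^p=\la\delta_0y,F(y)\ra=\la\delta y,F(y)\ra=\tr(ww^*|y^*|^p)+\tr(w^*w|y|^p).
$$
This forces $y\in X_2(w)$, and then $h=(h+y)-y\in X_2(w)$.

By \eqref{calculus}, the element $z=j_sF(y)=2\{F(y),h^{1/2},h^{1/2}\}$ lies in $\cZ_w\cap\L^1$. It is a nonzero element of $\L^1_1(e)$. So $b=u(z)$ lies in $\cM_1(e)$, and both $b$ and $e$ belong to $Z(X_2(w))$. By $(*)$, $b\in B$. But $\la j_sb,F(y)\ra=\la b,z\ra=\norm z_1\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$1\Rightarrow2$. If $1<p<2$, Lemma \ref{calvert} and Proposition \ref{suff} allow us to replace $X$ by $F(X)\subset\L^{p^*}$. So we assume that $p=1$ or $p>2$, and that $X\neq\{0\}$.

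Suppose first that $X$ is separable. A maximal family $(x_n)$ of pairwise orthogonal unit vectors of $X$ is countable. The element $x=\sum2^{-n}x_n$ satisfies $X_0(u(x))=\{0\}$. After normalization and reduction, $x=h$ is positive of norm one. The hypotheses of Proposition \ref{core} hold by Lemmas \ref{hess}, \ref{jordan} and \ref{dense} if $p>2$, and by Lemma \ref{one} if $p=1$. This gives 2.

In general, let $\cZ$ be the measurable triple generated by $X$, and let $y\in\cZ\cap\L^p$. By metrizability, $y$ lies in the measurable triple generated by a countable subset of $X$. This subset is contained in a separable subspace $X'$ which is contractively complemented in $X$. For reflexive spaces this is \cite{Lin66}, and for preduals of $\JW^*$-triples it is \cite[Corollary 1.3]{BHKPP18}. By the separable case, $y\in X'\subset X$.

By Proposition \ref{suff}, assertion 2 implies 1, 3, 4 and the final statements. The projection $E$ is unique because 4 prescribes both its range and its kernel $(X^{(1)})^\perp$.

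If 3 holds, then $X^{(4)}$ is contractively complemented by Lemma \ref{calvert}. If 4 holds, then $X^{(1)}=\Ran E^\dagger$ is contractively complemented. In both cases, the implication $1\Rightarrow2$ for this space, together with Proposition \ref{suff}, gives 2 for $X$.
\end{proof}

\section{Isometric classification of the ranges}\label{Sec-class}

\begin{lemma}\label{graph}
Suppose $1\leq p,q<\infty$ with $p\neq2$. Let $T\colon X\to X'$ be a surjective linear isometry between contractively complemented subspaces of $\L^p(\cM)$ and $\L^p(\cM')$. Then $\mu_{p,q}T\mu_{q,p}$ is a linear isometry from $X^{(q)}$ onto $X'^{(q)}$.
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be contractive projections onto $X$ and $X'$. The map
$$
(y,y')\mapsto(x,Tx),\qquad\text{where }x=\tfrac12(Py+T^{-1}P'y'),
$$
is a projection from $\L^p(\cM\oplus\cM')$ onto the graph of $T$. It is contractive, since $2\norm x^p\leq\norm y^p+\norm{y'}^p$. By Theorem \ref{main}, the Mazur image of this graph is a linear subspace. This image is the graph of the norm preserving bijection $\mu_{p,q}T\mu_{q,p}$.
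\end{proof}

For full $\L^p$-spaces, this lemma is contained in Sherman's description of the surjective isometries \cite{She05}. In particular, an involutive $*$-antiautomorphism $\alpha$ of $\cN$ defines a linear isometry $\alpha_p=\mu_{1,p}\alpha^\dagger\mu_{p,1}$ of $\L^p(\cN)$.

\begin{proof}[Proof of Theorem \ref{class}]
By Lemma \ref{graph}, $X$ and $X'$ are isometric if and only if $X^{(1)}$ and $X'^{(1)}$ are. These spaces are the preduals of $Z(X)$ and $Z(X')$. The surjective linear isometries between $\JW^*$-triples are the triple isomorphisms, and they are weak* continuous (see \cite{Chu12}). This proves the first assertion.

We next compute the triples of the listed spaces. The space $e\L^p(\cN)$ is contractively complemented, with triple $e\cN$. The space $\{x:\alpha_px=\pm x\}$ is the Mazur image of the range of $\frac12(\Id\pm\alpha^\dagger)$. So it is contractively complemented, and its triple is isomorphic to $\{m\in\cN:\alpha(m)=\pm m\}$.

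Let $V$ be a weak* closed subtriple of an algebra with a normal faithful finite trace, and let $V^p$ be its closure in the tracial $\L^p$-space. The Mazur maps preserve $V$, so $\mu_{p,q}(V^p)=V^q$. Hence $V^p$ is contractively complemented. We have $Z(V^p)=V$, by the proof of Lemma \ref{closure} and because the partial isometries of $V$ span a dense subspace of $V$. Take $V=\L^\infty(\Omega)\ovl\otimes\mathrm{Sp}_I$, where the closed span $\mathrm{Sp}_I$ of the $s_i$ is the spin factor of dimension $|I|$. Then $V^p=\L^p(\Omega,\mathrm{Sp}^p_I)$. Finally, the triple of an $\ell^p$-sum is the $\ell^\infty$-sum of the triples.

By the structure theorem of Horn and Neher \cite{Hor87}, \cite{HoN88}, every $\JW^*$-triple is isomorphic to an $\ell^\infty$-sum of triples of the forms $e\cN$, $\{m\in\cN:\alpha(m)=m\}$ and $\L^\infty(\Omega)\ovl\otimes C$. Here $C$ is a rectangular, symmetric, antisymmetric or spin Cartan factor, and $\Omega$ can be taken finite. In the first three cases, $\L^\infty(\Omega)\ovl\otimes C$ has the form $e\cN$ or $\{m\in\cN:\alpha(m)=\pm m\}$. So every $\JW^*$-triple is isomorphic to the triple of a space in the list, and the first assertion finishes the proof.
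\end{proof}

It is conjectured in \cite[Conjecture 9.1]{Arh24} that, in the $\sigma$-finite case, the ranges are up to isometry exactly certain interpolation spaces $\L^p(Z,\varphi)$ attached to $\JW^*$-triples. For $Z=\M_2$ and a faithful state $\varphi=\tr(D\,\cdot)$, this space is isometric to $(\M_2,S^1_2)_{1/p}$, where $\M_2$ is embedded in $S^1_2$ by $y\mapsto D\circ y$ \cite[Section 8]{Arh24}.

\begin{prop}\label{counter}
Suppose $1<p<\infty$ with $p\neq2$. For some faithful state $\varphi$, this interpolation space is not isometric to any contractively complemented subspace of a noncommutative $\L^p$-space.
\end{prop}

\begin{proof}
Suppose the contrary. There are finitely many $\JW^*$-triples of dimension $4$ up to isomorphism. So, by Theorem \ref{class}, these interpolation spaces fall into finitely many isometry classes. They depend continuously on $D$ for the Banach--Mazur distance, and the trace gives $S^p_2$. Hence all of them are isometric to $S^p_2$.

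Let $D=\operatorname{diag}(d_1,d_2)$ and $c=(d_1+d_2)/(2\sqrt{d_1d_2})$. Let $T_\zeta$ multiply the off-diagonal entries of a matrix by $\zeta$, so that $D\circ y=D^{1/2}T_c(y)D^{1/2}$. The substitution $g(z)=D^{z/2}T_{c^z}(f(z))D^{z/2}$ in the definition of the interpolation norm identifies our space with $\M_2$, normed by
$$
N_c(y)=\inf_{g(1/p)=y}\ \sup_{t\in\R}\max\big\{\norm{T_{c^{-\ii t}}g(\ii t)}_\infty,\norm{T_{c^{-\ii t}}g(1+\ii t)}_1\big\}.
$$
Here $g$ runs over the bounded continuous functions on the closed strip which are analytic inside. We have $\max|y_{ij}|\leq N_c(y)\leq\sum|y_{ij}|$.

Replacing $g$ by $T_{c^{-\ii\varepsilon}}g(\cdot+\ii\varepsilon)$ does not change the supremum. Take $0\leq\varepsilon\leq2\pi/\log c$ and apply Cauchy's estimate to the entries of $g$. We obtain
$$
N_c(T_\zeta y)\leq\big(1+O(1/\log c)\big)N_c(y),\qquad|\zeta|=1.
$$
The norms $N_c$ are also invariant under left and right multiplication by diagonal unitaries. So a cluster point of $N_c$ as $c\to\infty$ is a norm which is invariant under independent rotations of the four entries, and which defines a space isometric to $S^p_2$. But the identity component of the isometry group of $S^p_2$ consists of the maps $y\mapsto vyw$ with $v,w$ unitary \cite{She05}. This group has rank $3$, so it contains no torus of dimension $4$.
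\end{proof}

\section{$2$-contractive and contractively decomposable projections}\label{Sec-tro}

\begin{proof}[Proof of Theorem \ref{tro}]
We start with a remark. Let $\mathbf X\subset\L^p(\M_2(\cM))$ be contractively complemented and stable under left and right multiplication by diagonal scalar matrices. By Lemma \ref{lie}, so are $\mathbf X^{(1)}$ and $Z(\mathbf X)$, and the corners $\mathbf X_{ij}$ are contractively complemented. Then
\begin{equation}\label{corner}
Z(\mathbf X)_{ij}=Z(\mathbf X_{ij}).
\end{equation}
The inclusion $\supset$ is clear. Conversely, let $m\in Z(\mathbf X)_{ij}$, and let $E_{ij}$ be associated with $\mathbf X_{ij}$ by Theorem \ref{main}. Then $e_{ij}\otimes(m-E_{ij}m)$ lies in $Z(\mathbf X)$ and annihilates $\mathbf X^{(1)}$, so it is zero.

The implications $2\Rightarrow1$ and $4\Rightarrow3$ are trivial.

$1\Rightarrow5$. By \eqref{corner}, $\M_2(Z(X))$ is a subtriple. It suffices to use the identity
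\begin{equation}\label{matrix}
2\{e_{11}\otimes a,e_{21}\otimes b,e_{22}\otimes c\}=e_{12}\otimes ab^*c.
\end{equation}

$3\Rightarrow5$. By \cite[Proposition 7.1]{Arh24}, there are positive contractive projections $P_1,P_2$ such that $\Phi=\left[\begin{smallmatrix}P_1&P\\P^\circ&P_2\end{smallmatrix}\right]$ is a positive projection. We check that $\Phi$ is contractive, following the argument of \cite{Bof26} for $\sigma$-finite algebras.

Let $H=h_1\oplus h_2$ with $h_i\in\Ran P_i$ positive. Then $\Phi$ fixes $H$ and $\Phi^\dagger$ fixes $H^{p-1}$. By the two parts of Theorem \ref{lift}, $\Phi$ is contractive on the corner defined by the support $s(H)$. These supports increase to a projection $e=e_1\oplus e_2$. The ranges of $\Phi$ and $\Phi^\dagger$ are spanned by positive elements whose diagonals have the form $H$ and $H^{p-1}$ respectively. So both ranges are supported by $e$, and $\Phi(y)=\Phi(eye)=\lim_H\Phi(s(H)ys(H))$. Hence $\Phi$ is contractive.

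The triple $Z(\Ran\Phi)$ contains $f=e_1\oplus0$. By \eqref{corner}, its $(1,2)$ corner is $Z(X)$. For $a,b,c$ in this corner, we have $ab^*=2\{a,b,f\}$ and $ab^*c=2\{ab^*,f,c\}$. So $Z(X)$ is a TRO.

$5\Rightarrow2$ and $4$. A contractive projection onto a sub-TRO is completely contractive \cite[Theorem 2.5]{EOR01}. Applying this to $E$, we see that $\M_2(X^{(1)})$ is contractively complemented. The measurable triple which it generates is stable under left and right multiplication by scalar unitary matrices. So this triple has the form $\M_2(\mathcal V)$. By \eqref{matrix}, $\mathcal V\mathcal V^*\mathcal V\subset\mathcal V$. By Theorem \ref{main}, $\mathcal V\cap\L^1=X^{(1)}$, and therefore $\mathcal V\cap\L^p=X$. Consider the $*$-algebra
$$
\mathcal R=\begin{bmatrix}\ovl{\operatorname{span}}\,\mathcal V\mathcal V^*&\mathcal V\\\mathcal V^*&\ovl{\operatorname{span}}\,\mathcal V^*\mathcal V\end{bmatrix},
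$$
where the closures are taken in measure. Let $\Phi$ be the contractive projection onto $\mathbf X=\mathcal R\cap\L^p(\M_2(\cM))$. By Lemma \ref{lie} and uniqueness, $\Phi=\left[\begin{smallmatrix}P_1&P\\P^\circ&P_2\end{smallmatrix}\right]$ for some contractions $P_i$. Each $\M_n(\mathcal R)$ is a measurable triple, and the associated projection has the same range and kernel as $\Id\otimes\Phi$. So $\Phi$ and $P$ are completely contractive.

By $1\Rightarrow5$, the selfadjoint space $\cN=Z(\mathbf X)$ is a TRO. Since $\mathbf X$ is stable under $x\mapsto|x|+|x^*|$, the supports of its positive elements increase to a unit $1_\cN$ of $\cN$. So $\cN$ is a von Neumann algebra. By Tomiyama's theorem, the associated projection $\mathbf E$ is a normal conditional expectation onto $\cN$. It is faithful on $1_\cN\M_2(\cM)1_\cN$, because it preserves $\tr(H^p\,\cdot)$ for every positive $H\in\mathbf X$.

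For such an $H$, \eqref{graded} gives $H^{1/2}\cN H^{1/2}\subset\mathbf X$ and $H^{1/2}\mathbf X^{(p^*)}H^{1/2}\subset\mathbf X^{(1)}$. Therefore
$$
\Phi(H^{1/2}mH^{1/2})=H^{1/2}\mathbf E(m)H^{1/2},\qquad m\in\M_2(\cM).
$$
The elements $H^{1/2}mH^{1/2}$ with $m\geq0$ are dense in the positive cone of the corner defined by $1_\cN$, and $\Phi=\Phi(1_\cN\cdot1_\cN)$. So $\Phi$ is positive. The same argument applies to $\M_n(\mathcal R)$. Hence $\Phi$ is completely positive, and $P$ is contractively decomposable.

Finally, $\mathbf E$ induces the canonical completely isometric $\cN$-bimodule embedding of $\L^p(\cN)$ into $\L^p(\M_2(\cM))$ (see \cite{JRS05}). Its range is $\mu_{1,p}(\Ran\mathbf E^\dagger)=\mathbf X$. With $e=(e_{11}\otimes1)1_\cN\in\cN$, it maps $e\L^p(\cN)(1_\cN-e)$ onto $e_{12}\otimes X$.
\end{proof}

\section{Bicontractive projections}\label{Sec-bic}

\begin{proof}[Proof of Theorem \ref{bic}]
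The case $p=2$ is clear, and by duality we may assume $p>2$. In order to use the reduction to a positive element, we work in a slightly more general situation. We suppose that $P$ and $P'$ are contractive projections with $PP'=P'P=0$, whose sum is the compression onto a corner $l\L^pr$. Let $X,X'$ be their ranges, $Z=Z(X)$ and $Z'=Z(X')$. Let $E,E'$ be given by Theorem \ref{main}. Note that $F(X')$ annihilates $X$.

\emph{Step 1. Let $h\in X$ be positive of norm one, with support $e$. Let $k\in X'$ be selfadjoint with support $e$, and suppose that $v=u(k)$ commutes with $h$. Then $\tr(h^pv)=0$.}

Write $v=f-g$, where $f,g$ are projections with $f+g=e$. We use the notation of Section \ref{Sec-local}. On $e\L^pe$ we have $P'=\Id-P$. By Lemma \ref{hess} and \eqref{local}, $P$ commutes there with $y\mapsto vyv$. By Lemma \ref{pos}, both $P$ and $y\mapsto vP'(vy)$ are positive there. Hence $0\leq fP(y)f\leq y$ for positive $y\in f\L^pf$, and likewise for $g$.

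The proof of Lemma \ref{jordan} and \eqref{formula} show that $P[m]_s=[Em]_s$ for $m\in e\cM e$. So $E$ preserves $f\cM f\oplus g\cM g$, and $0\leq fE(m)\leq m$ for positive $m\in f\cM f$. Applying this to a projection $f_0\leq f$ and to $f-f_0$, we see that $fE(f)$ commutes with $f_0$. The same holds for $gE(g)$ in $g\cM g$. Thus $c=E(f)$ is central in $f\cM f\oplus g\cM g$, and it commutes with $h$.

The element $y=(f-c)h$ lies in $X'$, and
$$
F(y)=\big((e-c)^{p-1}f-c^{p-1}g\big)h^{p-1}.
$$
It annihilates $\psi(c)h\in X$ for every bounded Borel function $\psi$. Since $j_1\psi(c)\in X^{(1)}$, we also have $\varphi(\psi(c)f)=\varphi(\psi(c)c)$. These two facts give
$$
(e-c)^{p-1}c=c^{p-1}(e-c).
$$
As $p\neq2$, the spectrum of $c$ is contained in $\{0,\frac12,1\}$.

Let $e_1$ be the spectral projection of $c$ at $1$. Then $\varphi(e_1g)=0$, so $e_1\leq f$. Hence $0=\la e_1h,F(k)\ra=\tr(e_1hk_+^{p-1})$, and $e_1=0$. The eigenvalue $0$ is excluded in the same way. So $c=\frac e2$ and $\varphi(f)=\frac12$, which proves Step 1.

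\emph{Step 2: $EE'=E'E=0$.} By symmetry, it suffices to show that $v=u(y)$ annihilates $X^{(1)}$ for every $y\in X'$. By \eqref{local} for $P'$, the space $X$ is invariant under $v\bx v$ and $Q_v$. So is $X^{(1)}$, by Lemma \ref{lie} and because $Q_v$ commutes with the Mazur maps on the Peirce $2$-space of $v$. It is therefore enough to prove that $\la\mu_{p,1}(x),v\ra=0$ for $x\in X$ of norm one with $Q_vx=x$.

Put $u=u(x)$. The element $v^*x$ is selfadjoint, and its polar part $\varepsilon=v^*u$ commutes with $|x|$. By \eqref{local}, $y'=\frac12(P_2(u)y+Q_uy)$ lies in $X'$. Moreover,
$$
u^*y'=\tfrac12\varepsilon\big(\varepsilon^2|y|\varepsilon^2+\varepsilon|y|\varepsilon\big)
$$
is selfadjoint with polar part $\varepsilon$. After reduction of $x$ to $|x|$, Step 1 gives $\la\mu_{p,1}(x),v\ra=\tr(\varepsilon|x|^p)=0$.

\emph{Step 3: $W=Z+Z'$ equals $l\cM r$.} By Step 2, $W$ is weak* closed. By Lemma \ref{lie}, $Z\bx Z$ commutes with $P$, so it preserves $X'$ and then $Z'$. Similarly, $Z'\bx Z'$ preserves $Z$.

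Let $h\in X$ be positive of norm one. By Step 2 and \eqref{formula}, $j_sZ'\subset X'$. For $k\in\{1,2\}$ and a nonzero $y\in X'_k(e)$, we have
$$
\la j_su(y),F(y)\ra=\tr(h|y^*|^{p-1})+\tr(h|y|^{p-1})>0.
$$
So $j_sZ(X'_k(e))$ is dense in $X'_k(e)$ by Lemma \ref{calvert}. The same argument applies to $X$. By \eqref{equiv}, the subspace $N_k=Z(X_k(e))+Z(X'_k(e))$ of $W$ is $\norm\cdot_\varphi$-dense in $(l\cM r)_k(e)$.

Both summands of $N_2$ are selfadjoint. For a selfadjoint $a$ in either summand, we have $\pi(a)w=2\{a,e,w\}=2\{e,a,w\}$, and the invariance properties above give $\pi(a)W\subset W$. By \eqref{trotter}, $\pi(a)W\subset W$ for all $a\in e\cM e$. In particular, $e\cM e\subset W$.

Let $\omega\in l\L^1r$ annihilate $W$. Then $P_2(e)\omega=0$, and $\omega_1=P_1(e)\omega$ annihilates $W$. By Sakai's Radon--Nikodym theorem \cite[Theorem 1.24.3]{Sak71}, there is a positive $a\in e\cM e$ such that
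$$
a\big(D+|(e\omega_1)^*|+|\omega_1e|\big)a=D.
$$
Then $a\omega_1\in D^{1/2}\L^2$ and $\omega_1a\in\L^2D^{1/2}$. So $\pi(a)\omega_1$ defines a $\norm\cdot_\varphi$-continuous functional. It vanishes on $N_1$, hence it is zero. Since $a$ has support $e$, we get $\omega_1=0$. Thus $\omega$ is orthogonal to $h$. By reduction and symmetry, $\omega$ is orthogonal to every element of $X\cup X'$. As $X+X'=l\L^pr$, we conclude that $\omega=0$.

We return to the case $l=r=1$. By Steps 2 and 3, $E'=\Id-E$, so $E$ is a bicontractive projection on $\cM$. By the theorem of Friedman and Russo \cite{FrR87}, $2E-\Id$ is an isometry. Its preadjoint $T$ equals $\Id$ on $X^{(1)}$ and $-\Id$ on $X'^{(1)}$. By Lemma \ref{graph}, $\mu_{1,p}T\mu_{p,1}$ is a linear isometry of $\L^p$. It coincides with $2P-\Id$ on $X$ and on $X'$, hence everywhere.
\end{proof}

\section{Open questions}\label{Sec-open}

By Lemma \ref{calvert}, when $p>1$ it suffices to test the third condition of Theorem \ref{main} at $q=p^*$. We do not know whether every other exponent would do.

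\begin{quest}
Let $X$ be a closed subspace of $\L^p(\cM)$ such that $X^{(q)}$ is a linear subspace for one exponent $q\neq p$. Is $X$ the intersection of $\L^p(\cM)$ with a measurable triple?
\end{quest}

Theorem \ref{class} attaches to every $\JW^*$-triple an $\L^p$-space which involves no choice of a functional. Our construction relies on an ambient von Neumann algebra.

\begin{quest}
Does this construction extend to all $\mathrm{JBW}^*$-triples, including the exceptional ones, so that the resulting class of spaces is stable under contractive projections?
\end{quest}

\end{document}
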